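# Isomorphisms of complete Pick algebras are spatial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every algebra isomorphism between the multiplier algebras of two separable irreducible complete Pick spaces is implemented by an invertible weighted composition operator between the spaces, taken on their maximal domains. More generally, every bounded isomorphism between weak-\* closed quotients of Drury–Arveson multiplier algebras is weak-\* continuous, completely bounded and spatial, with universal bounds. Consequently, the two Banach–Mazur distances of Ofek, Pandey and Shalit agree up to a factor of 2 in all dimensions. The proof rests on a fixed point factorization theorem and on an extension of Bourgain's cotype theorem from $H^\infty$ to all these algebras.

## 1. Introduction

Let $1\le d\le\infty$. The Drury–Arveson space $H^2_d$ is the Hilbert function space on the ball $\mathbb B_d$ with kernel $k(x,y)=(1-\langle x,y\rangle)^{-1}$. Write $\mathcal M_d$ for its multiplier algebra. A nonzero closed subspace $N\subset H^2_d$ is *coinvariant* if it is invariant under the adjoints of all multipliers. For such $N$, put
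$$\pi_N(\varphi)=P_NM_\varphi|_N,\qquad \mathcal M_N=\pi_N(\mathcal M_d).$$

A *variety* $V\subset\mathbb B_d$ is a nonempty common zero set of multipliers. The coinvariant subspace $\mathcal H_V=\overline{\operatorname{span}}\{k_x:x\in V\}$ is a Hilbert function space on $V$, and its multiplier algebra is $\mathcal M_V:=\mathcal M_{\mathcal H_V}$. Every separable irreducible complete Pick space is some $\mathcal H_V$, after rescaling and passing to its maximal domain [AM, DRS2].

The isomorphism problem of Davidson, Ramsey and Shalit asks what the algebra $\mathcal M_V$ remembers about $V$ and $\mathcal H_V$; see the survey [SS]. Ofek, Pandey and Shalit [OPS] made the question quantitative. Their work led Deb, Nureliyan and Shamovich [DNS] to the Grassmannian of $n$-dimensional coinvariant subspaces, which carries a bundle of Hilbert spaces $N$ and a bundle of operator algebras $\mathcal M_N$. Underlying all this work is the question whether the algebra determines the Hilbert space, and with what control.

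### Previous results

- Completely isometric isomorphisms $\mathcal M_V\to\mathcal M_W$ are unitarily implemented [DRS2].
- Suppose the balls are finite dimensional, and each of $V,W$ is a finite union of irreducible varieties and a discrete variety. Then every isomorphism is composition with a multiplier biholomorphism [DRS2]. A multiplier biholomorphism need not induce an isomorphism [DHS].
- Isomorphic algebras were known to be similar in special classes. These include homogeneous varieties in finite dimensional balls [DRS1, H1] and suitably embedded discs and finite Riemann surfaces [APV, KMS]. Hartz [H2, Proposition 6.9] proved that standard graded complete Pick spaces with the same multipliers coincide.
- For finite sets of a fixed cardinality, the spaces are close if and only if the algebras are close in the completely bounded sense [OPS]. The estimates depend on the sets.
- For noncommutative varieties, weak-\* continuous isomorphisms correspond to bi-Lipschitz noncommutative biholomorphisms of similarity envelopes [SSS, SSSS]. Whether bounded isomorphisms must be completely bounded is asked, in that more general setting, in [SSSS].

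### New results

We answer the question with no assumption on dimension, regularity, symmetry or multiplicities.

**Theorem A.** *Let $N\subset H^2_d$ and $N'\subset H^2_e$ be coinvariant, where $1\le d,e\le\infty$. Let $\theta:\mathcal M_N\to\mathcal M_{N'}$ be a bounded algebra isomorphism. Then:*

*(a) $\theta$ is a weak-\* homeomorphism.*

*(b) $\theta$ is completely bounded, and $\|\theta\|_{cb}\le 600^2\,\|\theta\|\,\|\theta^{-1}\|$.*

*(c) For every $\varepsilon>0$ there is an invertible operator $T:N\to N'$ with $\theta(a)=TaT^{-1}$ for all $a$, and*
$$\|T\|\,\|T^{-1}\|\le\big(\|\theta\|_{cb}\|\theta^{-1}\|_{cb}\big)^2+\varepsilon .$$

For varieties this gives a necessary and sufficient condition for isomorphism. For kernels, $K_1\preceq K_2$ means that $K_2-K_1$ is positive semidefinite.

**Corollary B.** *For arbitrary varieties $V\subset\mathbb B_d$ and $W\subset\mathbb B_e$, the following are equivalent.*

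1. *$\mathcal M_V$ and $\mathcal M_W$ are isomorphic as complex algebras.*
2. *There are a bijection $F:W\to V$ and a zero-free function $g$ on $W$ such that $f\mapsto g\cdot(f\circ F)$ is an invertible operator $\mathcal H_V\to\mathcal H_W$.*
3. *There are a bijection $F:W\to V$, a function $g$ on $W$, and $c\ge1$ such that*
$$\frac{c^{-1}}{1-\langle x,y\rangle}\preceq\frac{g(x)\overline{g(y)}}{1-\langle F(x),F(y)\rangle}\preceq\frac{c}{1-\langle x,y\rangle}\qquad\text{on }W\times W.$$

*Every isomorphism has the form $a\mapsto a\circ F$ for such an $F$. Both $F$ and $F^{-1}$ extend to bounded row multipliers on the balls.*

Following [OPS], let $\rho_{RK}(V,W)$ be the infimum of $\log(\|T\|\|T^{-1}\|)$ over the operators in (2). Let $\rho_M(V,W)$ be the infimum of $\log(\|\theta\|_{cb}\|\theta^{-1}\|_{cb})$ over isomorphisms. Define $\rho_B$ in the same way with ordinary norms.

**Corollary C.** *For all pairs of varieties, finite or infinite,*
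$$\tfrac12\rho_M\le\rho_{RK}\le2\rho_M,\qquad \rho_B\le\rho_M\le2\rho_B+4\log600 .$$

Thus $\rho_{RK}$ and $\rho_M$ are bi-Lipschitz equivalent on the moduli space of $n$-point complete Pick spaces, uniformly in $n$. Theorem A gives the same comparison between the fibres of the two bundles over the entire Grassmannian of [DNS], including the locus where points collide.

The main analytic ingredient is of independent interest. Write $\|(a_j)\|_{\rm col}=\|\sum a_j^*a_j\|^{1/2}$, and let $\mathbb E$ denote the average over $\omega\in\Omega=\{1,i,-1,-i\}^n$.

**Theorem D.** *Let $N$ be coinvariant and $a_1,\dots,a_n\in\mathcal M_N$. There is a function $\psi:\Omega\to\mathcal M_N$ such that*
$$\mathbb E\,\overline{\omega_j}\,\psi_\omega=a_j\quad(1\le j\le n),\qquad\max_\omega\|\psi_\omega\|\le600\,\|(a_j)\|_{\rm col}.$$
*Consequently, the dual of $\mathcal M_N$ has cotype 2, and every bounded linear map $u$ from $\mathcal M_N$ to a Hilbert space satisfies*
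$$\Big(\sum_j\|u(a_j)\|^2\Big)^{1/2}\le600\,\|u\|\,\|(a_j)\|_{\rm col}.\tag{1}$$

For $H^\infty$ this is Bourgain's theorem [Bo]. Its cotype assertion was recently extended in a different direction, to subdiagonal algebras [GHXZ]. We use neither result.

Our proof of Theorem D follows the scheme of analytic truncations and partitions of unity of Bourgain and Kislyakov [Bo, Ki], followed by an iteration as in [HM]. Boundary moduli are unavailable here. We replace them by the Sarason function, as in [AHMR], and by a new accretive majorant. The similarity comes from Brouwer's theorem, applied to a continuous version of the Jury–Martin factorization. That step is modelled on Rubio de Francia's method for factoring weights.

## 2. Preliminaries

The map $\pi_N$ is a weak-\* continuous unital homomorphism, and $P_NM_\varphi=\pi_N(\varphi)P_N$. Polynomials are weak-\* dense in $\mathcal M_d$. On bounded subsets of $\mathcal M_d$ the weak-\* topology is metrizable, and weak-\* convergence is equivalent both to pointwise convergence and to weak convergence in $H^2_d$.

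We use the following published theorems. They hold for all $1\le d\le\infty$.

**(CL) Commutant lifting** [BTV, Po1]. Let $\mathcal K_j\subset H^2_d\otimes\mathcal E_j$ be coinvariant, $j=1,2$. Suppose $X:\mathcal K_1\to\mathcal K_2$ is bounded and intertwines the compressions of all scalar multipliers. Then there is a multiplier $\Gamma:H^2_d\otimes\mathcal E_1\to H^2_d\otimes\mathcal E_2$ with $\|\Gamma\|=\|X\|$ and $P_{\mathcal K_2}\Gamma=XP_{\mathcal K_1}$.

In particular, $\mathcal M_N$ is its own commutant, so it is weak-\* closed. Also, matrices over $\mathcal M_N$ lift to matrices over $\mathcal M_d$ of the same norm.

**(S) Smirnov factorization** [AHMR, Theorem 1.1]. If $F\in H^2_d\otimes\ell^2$ and $\|F\|\le1$, then $(1-\chi)F$ is a contractive column multiplier for some contractive $\chi\in\mathcal M_d$ with $\chi(0)=0$.

**(JM) Jury–Martin factorization** [JM]. Every $F\in H^2_d\otimes\ell^2$ equals $\Phi f$, where $\Phi$ is a contractive column multiplier, $f\in H^2_d$ and $\|f\|\le\|F\|$. By compression, the same holds for $N$ and $\mathcal M_N$.

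**(CR) The column-row property** [H3]. In $\mathcal M_d$, if $\sum a_j^*a_j\le I$, then $\sum a_ja_j^*\le I$. By lifting and compressing, the same holds in $\mathcal M_N$.

**(P) Paulsen's theorem** [Pa, Theorem 9.1]. If $\theta$ is a unital completely bounded representation of an operator algebra, then $S^{-1}\theta(\cdot)S$ is completely contractive for some invertible $S$ with $\|S\|\|S^{-1}\|=\|\theta\|_{cb}$.

**Lemma 2.1.** *If $\chi\in\mathcal M_d$ is contractive and $\chi(0)=0$, then $I-\pi_N(\chi)$ is injective.*

*Proof.* By the Schwarz lemma, $|\chi|<1$ on $\mathbb B_d$, so $M_\chi$ has no nonzero fixed vector. A contraction and its adjoint have the same fixed vectors. Hence $M_\chi^*$, its restriction $\pi_N(\chi)^*$, and $\pi_N(\chi)$ have none either. ∎

### Fock space and truncations

Let $\mathcal F_d$ be the full Fock space, with orthonormal basis $(e_w)$ indexed by words and with vacuum vector $1$. Let $L_ie_w=e_{iw}$ and $R_ie_w=e_{wi}$. The commutant $\mathcal L_d$ of the $R_i$ is the weakly closed unital algebra generated by the $L_i$ [DP, Po2]. We identify $H^2_d$ with the symmetric tensors in $\mathcal F_d$, so that $L_i^*|_{H^2_d}=M_{z_i}^*$ [Ar].

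For $m\ge1$ put $r=\min(d,m)$. Let $E_m$ be the space of polynomials of degree at most $m$ in $z_1,\dots,z_r$. It is finite dimensional and coinvariant, and the projections $P_m=P_{E_m}$ increase strongly to the identity of $H^2_d$.

Put $\mathcal B_m=\mathcal M_{E_m}$. This algebra is commutative and has $1$ as a cyclic vector. Hence $a\mapsto a1$ is a linear bijection $\mathcal B_m\to E_m$. We write
$$\|a\|_2=\|a1\|.$$
Compression to $E_m\subset\mathcal F_r$ is a unital homomorphism $q:\mathcal L_r\to\mathcal B_m$. For $f\in E_m$, let $\tilde f$ be the unique polynomial in $L_1,\dots,L_r$ with $\tilde f1=f$. We use the same notation for $f\in\mathcal B_m$, so that $q(\tilde f)=f$.

## 3. Proof of Theorem D

We first work in $\mathcal B=\mathcal B_m$, with constants independent of $m$. Real and imaginary parts are taken in the operator sense. An operator is *accretive* if its real part is positive semidefinite.

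**Lemma 3.1 (truncation).** *For $f\in\mathcal B$, define $v_f\in\mathcal B$ by $v_f1=2f^*f1-\|f\|_2^2\,1$. Then $\operatorname{Re}v_f\ge f^*f$. For $s>0$, the element*
$$\tau_s(f)=f(1+s^2v_f)^{-1}\in\mathcal B$$
*depends continuously on $f$ and satisfies*
$$\|\tau_s(f)\|\le\frac1{2s},\qquad\|f-\tau_s(f)\|_2\le s\,\|f^*f1\|.$$

*Proof.* The relations $L_i^*L_j=\delta_{ij}I$ give
$$\tilde f^*\tilde f=\|f\|_2^2+p+p^*,$$
where $p$ is a polynomial in the $L_i$ without constant term. Applying this to $1$ gives $p1=f^*f1-\|f\|_2^2\,1$. Thus $v_f=q(\|f\|_2^2+2p)$, and
$$\operatorname{Re}v_f=P_{E_m}\tilde f^*\tilde f|_{E_m}\ge f^*f.$$
In particular $1+s^2v_f$ is invertible, and $\tau_s$ is continuous. We also have $\|v_f\|_2^2=4\|f^*f1\|^2-3\|f\|_2^4$, so $\|v_f\|_2\le2\|f^*f1\|$.

For every $y\in E_m$,
$$\|(1+s^2v_f)y\|^2\ge4s^2\operatorname{Re}\langle v_fy,y\rangle\ge4s^2\|fy\|^2.$$
This is the first bound. The second follows from $f-\tau_s(f)=s^2\tau_s(f)v_f$. ∎

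**Lemma 3.2 (accretive majorant).** *For every density matrix $\rho$ on $E_m$, there is $h\in\mathcal B$ with $\operatorname{Re}h$ positive definite, $\|h\|_2^2\le9/2$, and*
$$\operatorname{tr}(\rho\,a^*a)\le\|ah\|_2^2\qquad(a\in\mathcal B).$$

*Proof.* Write $\operatorname{tr}(\rho\,a^*a)=\sum\|ax_j\|^2$, where $\sum\|x_j\|^2=1$. By (JM), $x_j=\phi_jg1$ for a contractive column $(\phi_j)$ over $\mathcal B$ and some $g\in\mathcal B$ with $\|g\|_2\le1$. Commutativity gives $\operatorname{tr}(\rho\,a^*a)\le\|ag\|_2^2$. So it suffices to find $h$ of the stated kind with $\|gh^{-1}\|\le1$.

Give $\mathcal B$ the real inner product $(a,b)=\operatorname{Re}\langle a1,b1\rangle$. Let $\mathcal S$ be the closed convex cone generated by the elements $u_f=\frac12(v_f+\|f\|_2^2)$, $f\in\mathcal B$. By Lemma 3.1, every element of $\mathcal S$ is accretive. Moreover,
$$(a,u_f)=\operatorname{Re}\langle a1,f^*f1\rangle=\operatorname{Re}\langle af1,f1\rangle.$$
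Hence any $a$ with $(a,b)\ge0$ for all $b\in\mathcal S$ is accretive as well.

Let $p$ be the point of $\mathcal S$ nearest to $g$, and put $p'=p-g$. Then $(p',b)\ge0$ for $b\in\mathcal S$, and $(p',p)=0$. So $g=p-p'$ is a difference of two orthogonal accretive elements. The element $h_1=p+p'$ therefore satisfies
$$\|h_1\|_2=\|g\|_2,\qquad\pm\operatorname{Re}g\le\operatorname{Re}h_1.$$
The same construction for $-ig$ gives $h_2$ with $\|h_2\|_2=\|g\|_2$ and $\pm\operatorname{Im}g\le\operatorname{Re}h_2$.

Put $h=h_1+h_2+\frac1{10}$ and $A=\operatorname{Re}h\ge\frac1{10}$. Then $\|h\|_2^2\le2.1^2<9/2$. For self-adjoint operators, $\pm B\le B'$ implies $|\langle Bx,y\rangle|\le\|B'^{1/2}x\|\|B'^{1/2}y\|$. Applying this to $\operatorname{Re}g$ and $\operatorname{Im}g$, and using Cauchy–Schwarz, we get
$$|\langle gx,y\rangle|\le\|A^{1/2}x\|\,\|A^{1/2}y\|.$$

Differentiating $\|e^{-th}x\|^2$ shows that $2\int_0^\infty\|A^{1/2}e^{-th}x\|^2dt=\|x\|^2$. The same identity holds for $h^*$. Since $g$ and $h$ commute, $gh^{-1}=2\int_0^\infty e^{-th}ge^{-th}\,dt$. Therefore
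$$|\langle gh^{-1}x,y\rangle|\le2\int_0^\infty\|A^{1/2}e^{-th}x\|\,\|A^{1/2}e^{-th^*}y\|\,dt\le\|x\|\|y\|.\qquad∎$$

**Lemma 3.3 (weighted truncation).** *Let $(a_j)_{j=1}^n$ be a contractive column over $\mathcal B$, and put $a_\omega=\sum\omega_ja_j$. Let $h\in\mathcal B$ have positive definite real part, and let $s>0$. There is $\psi:\Omega\to\mathcal B$ with*
$$\max_\omega\|\psi_\omega\|\le5/s,\qquad\mathbb E\|(a_\omega-\psi_\omega)h\|_2^2\le200s^2\|h\|_2^2.$$

*Proof.* By (CR),
$$\mathbb E(a_\omega^*a_\omega)^2=\Big(\sum_ja_j^*a_j\Big)^2+\sum_{j\ne l}a_j^*a_la_l^*a_j\le2I.\tag{2}$$

For $t>0$ define
$$\eta_t=th(t+h)^{-2},\qquad\gamma_t=h^2(t+h)^{-2},$$
and let $d\mu=dt/t$ on $(0,\infty)$. Clearly $\eta_th=t\gamma_t$. Accretivity gives $\|hy\|\le\|(t+h)y\|$, so $\|\gamma_t\|\le1$. For $\operatorname{Re}z>0$ we have $\int_0^\infty tz^4(t+z)^{-6}dt=1/20$. The holomorphic functional calculus then gives the partition of unity
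$$20\int\eta_t\gamma_t\eta_t\,d\mu=I.\tag{3}$$

For $x\in E_m$ and $y=(t+h)^{-2}x$,
$$\frac d{dt}\|t(t+h)^{-1}x\|^2=2t\operatorname{Re}\langle hy,(t+h)y\rangle\ge2t\|hy\|^2=\frac2t\|\eta_tx\|^2.$$
Integrating, we obtain
$$\int\|\eta_tx\|^2d\mu\le\tfrac12\|x\|^2.\tag{4}$$
The same argument applies to $\eta_t^*$. By duality, for square integrable vector functions $x_t$,
$$\Big\|\int\eta_tx_t\,d\mu\Big\|^2\le\tfrac12\int\|x_t\|^2d\mu.\tag{5}$$

Now define
$$\psi_\omega=20\int\eta_t\,\tau_s(a_\omega\gamma_t)\,\eta_t\,d\mu.$$
By (4), (5) and Lemma 3.1, $\|\psi_\omega\|\le20\cdot\frac12\cdot\frac1{2s}=5/s$.

Put $r_{t,\omega}=a_\omega\gamma_t-\tau_s(a_\omega\gamma_t)$. Lemma 3.1, the bound $\|\gamma_t\|\le1$, and (2) give
$$\mathbb E\|r_{t,\omega}\|_2^2\le s^2\,\mathbb E\|a_\omega^*a_\omega\gamma_t1\|^2\le2s^2\|\gamma_t1\|^2.$$
By (3) and commutativity,
$$(a_\omega-\psi_\omega)h=20\int\eta_t\,t\gamma_t\,r_{t,\omega}\,d\mu.$$
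Using (5) and then (4), we conclude that
$$\mathbb E\|(a_\omega-\psi_\omega)h\|_2^2\le200\int t^2\,\mathbb E\|r_{t,\omega}\|_2^2\,d\mu\le400s^2\int\|\eta_th1\|^2d\mu\le200s^2\|h\|_2^2.\qquad∎$$

*Proof of Theorem D.* Let $(a_j)$ be a contractive column over $\mathcal B_m$. For a density matrix $\rho$ and a function $\psi:\Omega\to\mathcal B_m$ with $\max_\omega\|\psi_\omega\|\le300$, put
$$J(\psi,\rho)=\mathbb E\operatorname{tr}\big(\rho\,(a_\omega-\psi_\omega)^*(a_\omega-\psi_\omega)\big).$$
Lemmas 3.2 and 3.3, with $s=1/60$, give $\min_\psi J(\psi,\rho)\le1/4$ for each $\rho$.

Both variables range over compact convex sets, and $J$ is continuous, convex in $\psi$ and affine in $\rho$. By the minimax theorem, one $\psi$ works for every $\rho$. Put $a_j'=a_j-\mathbb E\,\overline{\omega_j}\psi_\omega$. Bessel's inequality gives
$$\sum_j\|a_j'x\|^2\le\mathbb E\|(a_\omega-\psi_\omega)x\|^2\le\tfrac14\|x\|^2.$$
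Thus $\|(a_j')\|_{\rm col}\le1/2$. Repeat the construction on this remainder and sum the resulting geometric series. This proves the first assertion for $\mathcal B_m$, with constant $600$.

For general $N$, lift a contractive column $(a_j)$ to a contractive column $(\varphi_j)$ over $\mathcal M_d$. Apply the case just proved to $(\pi_{E_m}(\varphi_j))$, and lift the resulting elements to $\psi^m_\omega\in\mathcal M_d$ of norm at most $600$. Then
$$P_m\big(\mathbb E\,\overline{\omega_j}\psi^m_\omega-\varphi_j\big)=0.$$
Along a subsequence, $\psi^m_\omega\to\psi_\omega$ weak-\* for every $\omega$, and $\mathbb E\,\overline{\omega_j}\psi_\omega=\varphi_j$. Compressing to $N$ proves the first assertion.

Inequality (1) is Bessel's inequality for $\omega\mapsto u(\psi_\omega)$. Finally, for bounded functionals $\lambda_j$ on $\mathcal M_N$,
$$\Big|\sum_j\lambda_j(a_j)\Big|=\Big|\mathbb E\Big(\sum_j\overline{\omega_j}\lambda_j\Big)(\psi_\omega)\Big|\le600\Big(\sum_j\|a_j\|^2\Big)^{1/2}\,\mathbb E\Big\|\sum_j\overline{\omega_j}\lambda_j\Big\|.$$
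Hence $(\sum\|\lambda_j\|^2)^{1/2}\le600\,\mathbb E\|\sum\overline{\omega_j}\lambda_j\|$. Each $\omega_j$ is distributed as $\frac{1+i}2(\epsilon_j+i\epsilon_j')$ with independent random signs, so the dual has cotype 2. ∎

## 4. Proof of Theorem A(a) and (b)

From now on $\theta$ is as in Theorem A. It is unital, and its inverse is bounded by the open mapping theorem. Write
$$\pi=\pi_N,\qquad\pi'=\pi_{N'},\qquad\sigma=\theta\circ\pi:\mathcal M_d\to\mathcal M_{N'}.$$

*Proof of (a).* Suppose $(\varphi_n)$ is bounded in $\mathcal M_d$ and tends to $0$ in the norm of $H^2_d$. We claim that $\sigma(\varphi_n)\to0$ weak-\*.

Let $b\in\mathcal M_{N'}$ be the weak-\* limit of a subsequence of $(\sigma(\varphi_n))$. Passing to a further subsequence and relabelling, assume $\sum n^2\|\varphi_n\|_{H^2_d}^2\le1$. Apply (S) to the column $(n\varphi_n)$. We obtain a contractive $\chi$ with $\chi(0)=0$ and
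$$\|(1-\chi)\varphi_n\|_{\mathcal M_d}\le1/n.$$
It follows that $\sigma(1-\chi)b=0$. Applying $\theta^{-1}$ gives $(I-\pi(\chi))\theta^{-1}(b)=0$. By Lemma 2.1, $b=0$, which proves the claim.

Let $\lambda$ be a weak-\* continuous functional on $\mathcal M_{N'}$, and put
$$\mathcal Z=\{\varphi\in\mathcal M_d:\|\varphi\|\le1,\ \lambda(\sigma(\varphi))=0\}.$$
By the claim, $\mathcal Z$ is norm closed in $H^2_d$. Being convex, it is weakly closed there, and hence weak-\* compact in $\mathcal M_d$. By (CL), the unit ball of $\ker(\lambda\circ\theta)$ is $\pi(\mathcal Z)$, which is weak-\* compact. The Krein–Šmulian theorem shows that $\lambda\circ\theta$ is weak-\* continuous. So $\theta$ is weak-\* continuous, and by symmetry so is $\theta^{-1}$. ∎

*Proof of (b).* Apply (1) to the maps $a\mapsto\theta(a)x$, $x\in N'$. This gives
$$\|(\theta(a_j))\|_{\rm col}\le600\,\|\theta\|\,\|(a_j)\|_{\rm col},$$
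and there is a corresponding bound for $\theta^{-1}$.

Let $A\in M_n(\mathcal M_N)$ and $F\in(N')^n$. By (JM), $F=\Psi x$, where $\Psi$ is a contractive column over $\mathcal M_{N'}$ and $\|x\|\le\|F\|$. With $\theta$ applied entrywise,
$$\theta(A)F=\theta\big(A\,\theta^{-1}(\Psi)\big)x.$$
Since $A\,\theta^{-1}(\Psi)$ is a column, the two column bounds give
$$\|\theta(A)F\|\le600^2\|\theta\|\|\theta^{-1}\|\|A\|\|F\|.\qquad∎$$

## 5. Simultaneous factorization

The next result will turn column-valued intertwiners into a single invertible one. It concerns arbitrary operators.

**Proposition 5.1.** *Let $C:H^2_e\to H^2_d\otimes\ell^2$ and $D:H^2_d\to H^2_e\otimes\ell^2$ be linear operators of norm less than $1$. There are cyclic vectors $f\in H^2_d$, $f'\in H^2_e$ and contractive column multipliers $\Phi,\Psi$ such that*
$$Cf'=\Phi f,\qquad Df=\Psi f'.$$

We need a version of (JM) in which the scalar factor varies continuously. Its construction uses Popescu's factorization of multi-Toeplitz operators [Po2], which we carry out explicitly.

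**Lemma 5.2.** *Fix $m\ge1$ and $\delta>0$. There is a continuous map $O:E_m\otimes\mathbb C^m\to E_m$ with*
$$\|O(F)\|^2\le\delta^2+\|F\|^2$$
*and the following property. For each $F=(f_1,\dots,f_m)$ there is a contractive column $(\phi_0,\dots,\phi_m)$ over $\mathcal M_d$ such that*
$$P_m(\phi_0O(F))=\delta,\qquad P_m(\phi_jO(F))=f_j\quad(1\le j\le m).$$

*Proof.* Put $f_0=\delta$ and $A=\sum_{j=0}^m\tilde f_j^*\tilde f_j$, acting on $\mathcal F_r$. Then $A\ge\delta^2I$, the operator $A$ is norm continuous in $F$, and $R_i^*AR_l=\delta_{il}A$.

In the equivalent inner product $[x,y]=\langle Ax,y\rangle$, the $R_i$ are therefore isometries with orthogonal ranges. The $[\,\cdot,\cdot\,]$-orthogonal complement of these ranges is spanned by the unit vector
$$\zeta=A^{-1}1\big/\langle A^{-1}1,1\rangle^{1/2}.$$
The closed subspaces $\sum_{|w|=n}R_w\mathcal F_r$ have zero intersection. By the Wold decomposition, $(R_w\zeta)_w$ is an orthonormal basis for $[\,\cdot,\cdot\,]$.

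Define $c$ by $cR_w1=R_w\zeta$. Then $c$ is bounded and invertible, commutes with every $R_i$, and satisfies $c^*Ac=I$. In particular, $c,c^{-1}\in\mathcal L_r$. Set
$$O(F)=q(c)^{-1}1=P_{E_m}c^{-1}1.$$
Then $\|O(F)\|^2\le\|c^{-1}1\|^2=\langle A1,1\rangle=\delta^2+\|F\|^2$.

The invertible element $q(c)\in\mathcal B_m$ is determined linearly by the vector $q(c)1=P_{E_m}\zeta$, which is continuous in $F$. Hence $O$ is continuous.

Finally, $(\tilde f_jc)_{j=0}^m$ is an isometric column, and $q(\tilde f_jc)O(F)=f_j$. Lift the contractive column $(q(\tilde f_jc))_j$ to $\mathcal M_d$ by (CL). ∎

*Proof of Proposition 5.1.* Choose $\delta>0$ with $\delta^2+\max(\|C\|,\|D\|)^2\le1$. Use primes for the objects belonging to $H^2_e$. Let $p_m$ be the projection of $\ell^2$ onto $\mathbb C^m$, and put
$$C_m=(P_m\otimes p_m)C,\qquad D_m=(P_m'\otimes p_m)D.$$
The continuous map $f\mapsto O(C_mO'(D_mf))$ takes the closed unit ball of $E_m$ into itself. By Brouwer's theorem it has a fixed point $f_m$. Put $f_m'=O'(D_mf_m)$. Then $\|f_m'\|\le1$ and $f_m=O(C_mf_m')$.

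Lemma 5.2 gives contractive columns $(\phi_{m,j})_{j\ge0}$, with $\phi_{m,j}=0$ for $j>m$, such that
$$P_m(\phi_{m,0}f_m)=\delta,\qquad P_m(\phi_{m,j}f_m)=(C_mf_m')_j\quad(j\ge1).\tag{6}$$
There are corresponding columns $(\psi_{m,j})$ for $f_m'$ and $D_mf_m$.

Pass to a subsequence along which $f_m\to f$ and $f_m'\to f'$ weakly, while $\phi_{m,j}\to\phi_j$ and $\psi_{m,j}\to\psi_j$ weak-\* for every $j$. The limit columns are contractive. The products $\phi_{m,j}f_m$ are bounded and converge pointwise, hence weakly, to $\phi_jf$. Since the projections tend strongly to the identity, (6) yields
$$\phi_0f=\delta,\qquad\phi_jf=(Cf')_j\quad(j\ge1).$$
The first identity shows that $f$ is cyclic. The others say that $Cf'=\Phi f$, where $\Phi=(\phi_j)_{j\ge1}$. The assertions about $f'$ follow in the same way. ∎

## 6. Proof of Theorem A(c)

Put $K=\|\theta\|_{cb}$ and $K'=\|\theta^{-1}\|_{cb}$. Both are finite by (b). Regard $N'$ as an $\mathcal M_N$-module through $\theta$. A *module map* is a bounded operator intertwining the actions on $N$, $N'$ or their multiples. This notion is symmetric in the two algebras. By commutativity, bounded columns over $\mathcal M_N$ or $\mathcal M_{N'}$ are module maps.

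**Lemma 6.1.** *There is a module map $X:N\otimes\ell^2\to N'$ with $I\le XX^*\le K^2I$.*

*Proof.* By (P), there is an invertible $S$ on $N'$ with $\|S^{-1}\|=1$ and $\|S\|=K$ such that $S^{-1}\theta(\cdot)S$ is completely contractive. The operators $Z_i=S^{-1}\sigma(z_i)S$ form a commuting row contraction. For a word $w$, write $Z_w$ and $z_w$ for the corresponding products. The operators
$$\Delta_n=\sum_{|w|=n}Z_wZ_w^*$$
decrease strongly to some $\Delta\ge0$.

*Step 1: $\Delta=0$.* Fix $y\in N'$ with $\|y\|\le1/K$. Choose finite sets $J_n$ of words of length $n$ such that
$$y_n=\sum_{w\in J_n}Z_wZ_w^*y\longrightarrow\Delta y\quad\text{in norm}.$$
The column of vectors $(SZ_w^*y)_{w\in J_n}$ has norm at most $1$. Apply (S) to it in $H^2_e$ and compress to $N'$. We obtain contractive multipliers $\chi_n\in\mathcal M_e$ with $\chi_n(0)=0$, and contractive columns $(b_{n,w})_w$ over $\mathcal M_{N'}$, such that
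$$(I-\pi'(\chi_n))SZ_w^*y=b_{n,w}P_{N'}1.\tag{7}$$

By (CL), $b_{n,w}=\sigma(\varphi_{n,w})$ for a column $(\varphi_{n,w})_w$ over $\mathcal M_d$ of norm at most $K'$. Put $h_n=\sum_{w\in J_n}z_w\varphi_{n,w}$. The row $(z_w)_{w\in J_n}$ is contractive, so $\|h_n\|_{\mathcal M_d}\le K'$. Also $h_n$ vanishes to order at least $n$ at $0$. Thus $h_n\to0$ weak-\*, and by (a), $\sigma(h_n)\to0$ weak-\*.

Multiply (7) by $\sigma(z_w)$ and sum over $J_n$. Since $\sigma(z_w)$ commutes with $\pi'(\chi_n)$ and $\sigma(z_w)S=SZ_w$, we get
$$(I-\pi'(\chi_n))Sy_n=\sigma(h_n)P_{N'}1.$$
Pass to a subsequence with $\chi_n\to\chi$ weak-\*, and take weak limits. This gives $(I-\pi'(\chi))S\Delta y=0$. By Lemma 2.1, $\Delta y=0$.

*Step 2: dilation.* We use the standard dilation of a pure commuting row contraction [Ar]. Define
$$Ux=\sum_we_w\otimes(I-\Delta_1)^{1/2}Z_w^*x\qquad(x\in N').$$
By Step 1, $\|Ux\|^2=\sum_{n\ge0}\langle(\Delta_n-\Delta_{n+1})x,x\rangle=\|x\|^2$. Since the $Z_i$ commute, $U$ takes values in $H^2_d\otimes N'$, which we regard as a subspace of $H^2_d\otimes\ell^2$. Moreover, $(M_{z_i}^*\otimes I)U=UZ_i^*$.

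Put $X=SU^*$. Then $I\le XX^*=SS^*\le K^2I$, and
$$X(M_\varphi\otimes I)=\sigma(\varphi)X\tag{8}$$
for polynomials $\varphi$. By (a), equation (8) holds for all $\varphi\in\mathcal M_d$.

*Step 3: $X$ vanishes on $N^\perp\otimes\ell^2$.* Let $f\in N^\perp$ with $\|f\|\le1$. By (S), $(1-\chi)f$ is a multiplier for some contractive $\chi$ with $\chi(0)=0$. For $0<t<1$, the function
$$f_t=\frac{1-\chi}{1-t\chi}\,f$$
is a multiplier and lies in the invariant subspace $N^\perp$. Hence $\pi(f_t)=0$. By (8), $X(f_t\otimes v)=\sigma(f_t)X(1\otimes v)=0$ for every $v\in\ell^2$. As $t\to1$, the $f_t$ have norm at most $2$ in $H^2_d$ and tend pointwise, hence weakly, to $f$. So $X(f\otimes v)=0$.

The restriction of $X$ to $N\otimes\ell^2$ is therefore the required module map. ∎

By symmetry, there is a module map $Y:N'\otimes\ell^2\to N$ with $I\le YY^*\le K'^2I$.

**Lemma 6.2.** *There are module maps $C:N'\to N\otimes\ell^2$ and $D:N\to N'\otimes\ell^2$ such that*
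$$XC=I,\qquad YD=I,\qquad\|C\|\le K',\qquad\|D\|\le K.$$

*Proof.* The module map $\Lambda=X(Y\otimes I):N'\otimes\ell^2\otimes\ell^2\to N'$ satisfies $\Lambda\Lambda^*\ge I$. Thus $\mathcal K=\operatorname{ran}\Lambda^*$ is a closed coinvariant subspace of $H^2_e\otimes\ell^2\otimes\ell^2$. The restriction $\Lambda|_{\mathcal K}$ is a bijection onto $N'$ which intertwines the compressed multipliers, and its inverse is contractive.

By (CL), this inverse lifts to a contractive column multiplier $\Gamma$. The compression $\Gamma_{N'}=(P_{N'}\otimes I)\Gamma|_{N'}$ is a contractive module map, and
$$\Lambda\Gamma_{N'}=\Lambda P_{\mathcal K}\Gamma|_{N'}=I.$$
Take $C=(Y\otimes I)\Gamma_{N'}$. The construction of $D$ is symmetric. ∎

*Proof of (c).* Let $\alpha>K'$ and $\beta>K$. Apply Proposition 5.1 to $\alpha^{-1}CP_{N'}$ and $\beta^{-1}DP_N$, obtaining $f,f',\Phi,\Psi$. The vectors $x=P_Nf$ and $x'=P_{N'}f'$ are cyclic for $\mathcal M_N$ and $\mathcal M_{N'}$. Let $\Phi_N$ and $\Psi_{N'}$ be the compressed columns. Projecting the two identities of the proposition gives
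$$Cx'=\alpha\Phi_Nx,\qquad Dx=\beta\Psi_{N'}x'.$$
Define module maps
$$T=\alpha X\Phi_N:N\to N',\qquad T'=\beta Y\Psi_{N'}:N'\to N.$$
Then $Tx=XCx'=x'$ and $T'x'=YDx=x$. A module map that fixes a cyclic vector is the identity. Hence $T'T=I$ and $TT'=I$.

Since $T$ is a module map, $\theta(a)=TaT^{-1}$. Finally, $\|T\|\|T^{-1}\|\le\alpha\beta KK'$, and this bound tends to $(KK')^2$ as $\alpha\downarrow K'$ and $\beta\downarrow K$. ∎

## 7. The corollaries

*Proof of Corollary B.* Assume (1). An isomorphism $\theta$ between semisimple commutative Banach algebras is bounded, so Theorem A gives $\theta(a)=TaT^{-1}$.

For $x\in W$, the nonzero vector $T^*k_x\in\mathcal H_V$ is a joint eigenvector of the $M_{z_i}^*$. Comparing Taylor coefficients shows that every such eigenvector in $H^2_d$ is a multiple of some $k_y$ with $y\in\mathbb B_d$. If $k_y\in\mathcal H_V$, then every multiplier vanishing on $V$ vanishes at $y$, so $y\in V$. Consequently
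$$T^*k_x=\overline{g(x)}\,k_{F(x)}\tag{9}$$
for a map $F:W\to V$ and a zero-free function $g$. The same argument for $T^{-1}$ shows that $F$ is bijective. Equation (9) says that $Tf=g\cdot(f\circ F)$. This proves (2), and shows that $\theta(a)=a\circ F$.

The coordinates of $F$ form the row $(\theta(z_i|_V))_i$, which has norm at most $\|\theta\|_{cb}$. By (CL), it extends to a bounded row multiplier on $\mathbb B_e$. The same applies to $F^{-1}$.

Conditions (2) and (3) both say that (9) extends linearly to an invertible operator $\mathcal H_W\to\mathcal H_V$, so they are equivalent. If they hold, conjugation by $T$ carries multiplication by $a$ to multiplication by $a\circ F$. Conjugation by $T^{-1}$ does the same with $F^{-1}$. This gives (1). ∎

*Proof of Corollary C.* If $T$ implements $\theta$, then $\|\theta^{\pm1}\|_{cb}\le\|T\|\|T^{-1}\|$. Thus $\rho_M\le2\rho_{RK}$, as observed in [OPS]. By the preceding proof, the operators supplied by Theorem A(c) are weighted composition operators, so $\rho_{RK}\le2\rho_M$. The inequality $\rho_B\le\rho_M$ is trivial. The last inequality follows from Theorem A(b), applied to $\theta$ and $\theta^{-1}$. ∎

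**Remarks.**

1. The weight $g$ cannot be omitted, even when both varieties contain $0$. The interpolating sequences $V=\{1-2^{-n}\}_{n\ge0}$ and $W=\{1-4^{-n}\}_{n\ge0}$ both have multiplier algebra $\ell^\infty$. With $g$ constant, condition (3) would force $1-|F(x)|\asymp1-|x|$. Counting points shows that no bijection has this property.

2. Taking $W=\mathbb D$ identifies the complete Pick spaces whose multiplier algebra is isomorphic to $H^\infty$. After relabelling their maximal domains, they are exactly those of the form $gH^2$, with $g$ zero-free and with an equivalent norm.

3. We do not know whether the additive constant in the comparison of $\rho_M$ with $\rho_B$ can be removed. The proofs use commutativity and the column-row property, so they leave open the question of [SSSS] for general noncommutative varieties.

## References

[AM] J. Agler, J. E. McCarthy, *Complete Nevanlinna–Pick kernels*, J. Funct. Anal. 175 (2000).

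[AHMR] A. Aleman, M. Hartz, J. E. McCarthy, S. Richter, *Factorizations induced by complete Nevanlinna–Pick factors*, Adv. Math. 335 (2018).

[APV] D. Alpay, M. Putinar, V. Vinnikov, *A Hilbert space approach to bounded analytic extension in the ball*, Commun. Pure Appl. Anal. 2 (2003).

[Ar] W. Arveson, *Subalgebras of C\*-algebras III: multivariable operator theory*, Acta Math. 181 (1998).

[BTV] J. A. Ball, T. T. Trent, V. Vinnikov, *Interpolation and commutant lifting for multipliers on reproducing kernel Hilbert spaces*, Oper. Theory Adv. Appl. 122 (2001).

[Bo] J. Bourgain, *New Banach space properties of the disc algebra and $H^\infty$*, Acta Math. 152 (1984).

[DHS] K. R. Davidson, M. Hartz, O. M. Shalit, *Multipliers of embedded discs*, Complex Anal. Oper. Theory 9 (2015).

[DP] K. R. Davidson, D. R. Pitts, *Invariant subspaces and hyper-reflexivity for free semigroup algebras*, Proc. London Math. Soc. 78 (1999).

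[DRS1] K. R. Davidson, C. Ramsey, O. M. Shalit, *The isomorphism problem for some universal operator algebras*, Adv. Math. 228 (2011).

[DRS2] K. R. Davidson, C. Ramsey, O. M. Shalit, *Operator algebras for analytic varieties*, Trans. Amer. Math. Soc. 367 (2015).

[DNS] P. Deb, J. Nureliyan, E. Shamovich, *Deformations of complete Pick spaces*, arXiv:2401.11473.

[GHXZ] Y. Gao, J. Huang, R. Xu, Y. Zhu, *Cotype 2 for Hardy quotients of noncommutative $L^1$-spaces*, arXiv:2612.01294.

[HM] U. Haagerup, M. Musat, *On the best constants in noncommutative Khintchine-type inequalities*, J. Funct. Anal. 250 (2007).

[H1] M. Hartz, *Topological isomorphisms for some universal operator algebras*, J. Funct. Anal. 263 (2012).

[H2] M. Hartz, *On the isomorphism problem for multiplier algebras of Nevanlinna–Pick spaces*, Canad. J. Math. 69 (2017).

[H3] M. Hartz, *Every complete Pick space satisfies the column-row property*, Acta Math. 231 (2023).

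[JM] M. T. Jury, R. T. W. Martin, *Factorization in weak products of complete Pick spaces*, Bull. London Math. Soc. 51 (2019).

[KMS] M. Kerr, J. E. McCarthy, O. M. Shalit, *On the isomorphism question for complete Pick multiplier algebras*, Integral Equations Operator Theory 76 (2013).

[Ki] S. V. Kislyakov, *Absolutely summing operators on the disc algebra*, St. Petersburg Math. J. 3 (1992).

[OPS] D. Ofek, S. K. Pandey, O. M. Shalit, *Distance between reproducing kernel Hilbert spaces and geometry of finite sets in the unit ball*, J. Math. Anal. Appl. 500 (2021).

[Pa] V. Paulsen, *Completely Bounded Maps and Operator Algebras*, Cambridge University Press, 2002.

[Po1] G. Popescu, *Isometric dilations for infinite sequences of noncommuting operators*, Trans. Amer. Math. Soc. 316 (1989).

[Po2] G. Popescu, *Multi-analytic operators on Fock spaces*, Math. Ann. 303 (1995).

[SS] G. Salomon, O. M. Shalit, *The isomorphism problem for complete Pick algebras: a survey*, arXiv:1412.7817.

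[SSS] G. Salomon, O. M. Shalit, E. Shamovich, *Algebras of noncommutative functions on subvarieties of the noncommutative ball: the bounded and completely bounded isomorphism problem*, arXiv:1806.00410.

[SSSS] M. Scherer, O. M. Shalit, E. Shamovich, M. Suryawanshi, *Isomorphisms and representations of noncommutative function algebras*, arXiv:2611.09389.
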